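\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\bV}{\mathbf V}
\newcommand{\bn}{\mathbf n}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\Z}{\mathcal Z}
\newcommand{\G}{\mathcal G}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Soliton resolution in the whole plane for the ZK equation]{Soliton resolution in the whole plane and absence of breathers for the Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider arbitrary finite energy solutions of the Zakharov-Kuznetsov equation in dimension $2$. We prove that, as $t\to+\infty$ outside a set of times of density zero, every such solution is a sum of decoupled solitary waves and of a remainder tending to zero in $L^p(\R^2)$, $2<p<\infty$. The decomposition holds in the whole plane, including the region occupied by the radiation. We also prove that every nonzero solution which is precompact modulo translations is a solitary wave, whatever its trajectory. In particular, the equation has no breather.

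The main difficulty is to exclude localized solutions which stay at rest or travel with the radiation, since no decay is available for them. We do so by means of a new inequality between the fluxes of mass, energy and transverse momentum.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Zakharov-Kuznetsov equation}
We study the real-valued solutions of
\begin{equation}\label{ZK}
\partial_tu+\partial_x(\Delta u+u^2)=0,\qquad t\in\R,\quad \bx=(x,y)\in\R^2 .
\end{equation}
This is the planar case of the Zakharov-Kuznetsov (ZK) model for ion-acoustic waves in a magnetized plasma \cite{ZK}. No integrable structure is known for it. The flow preserves
\[
M(u)=\int u^2\qquad\text{and}\qquad E(u)=\int\Big(\frac12|\nabla u|^2-\frac13u^3\Big),
\]
and the equation is invariant under translations, under the scaling $u\mapsto cu(c^{3/2}t,c^{1/2}\bx)$, and under the reflections
\begin{equation}\label{sym}
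(t,x)\mapsto(-t,-x),\qquad y\mapsto-y .
\end{equation}

The Cauchy problem is globally well-posed in $H^1(\R^2)$ \cite{Fam}, and the conservation laws bound the $H^1$ norm. We use the version in \cite[Theorem 1.1]{MoPi}: for $s>\frac12$ and data in $H^s$, there is a unique solution in $C([0,T]:H^s)\cap X_T^{s,\frac12+}$, where $X_T^{s,\frac12+}$ is the Bourgain space. The time $T$ and the norm of the solution are controlled by the $H^s$ norm of the data, and the solution depends continuously on the data.

\subsection{Solitary waves}
Up to translations, $-\Delta Q+Q=Q^2$ has exactly one positive solution in $H^1(\R^2)$ \cite{GNN,Kwo}. For $c>0$, set $Q_c=cQ(\sqrt c\,\cdot)$. The \emph{solitary waves} are the translates of $Q_c(x-ct,y)$. One has
\[
M(Q_c)=cM(Q),\qquad E(Q_c)=-\tfrac c4M(Q_c),
\]
and the translates of $Q_c$ are the only minimizers of $E$ among the functions of mass $M(Q_c)$ \cite{Wei,Kwo}.

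The dynamics near these waves is well understood. They are orbitally stable \cite{deB}. C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} proved their asymptotic stability in half-planes $x>\beta t$, following the method of Martel and Merle \cite{MM01}. The key step is a Liouville theorem near $Q$, which uses a sign condition checked numerically. Multi-solitons were constructed by Valet \cite{Val}. Pilod and Valet proved their asymptotic stability \cite{PV1}, and described for all times the collision of two waves with nearly equal speeds and nearly aligned centers \cite{PV2}.

\subsection{Large solutions and the soliton resolution conjecture}
The works above are perturbative. They do not say what comes out of a general collision, or of general data. The expected answer, supported by the simulations in \cite{KRS}, is the \emph{soliton resolution conjecture}: only solitary waves and dispersing radiation remain.

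Results of this type are known for integrable equations, such as KdV \cite{ES} and Benjamin-Ono \cite{GGM}. For the energy-critical wave equation without symmetry, the resolution is known along a sequence of times \cite{DJKM}. For other non-integrable models one can often extract a compact object from the dynamics \cite{Tao2,DKM}, but identifying this object is a separate problem. It may be a \emph{breather}, that is, a localized solution which is periodic in time up to translations and is not a traveling wave. This happens for the modified KdV equation, whose breathers can move in either direction.

For large solutions of \eqref{ZK}, the closest result we know is that of Mendez, Mu\~noz, Poblete and Pozo \cite{MMPP}, building on \cite{MuPo}. They prove decay along a sequence of times in boxes of sublinear size which avoid the solitary waves. Breathers of a special quasimonochromatic form are studied in \cite{FFMP}.

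\subsection{Statement of the results}
A set $\mathcal T\subset\R_+$ has \emph{density one} if $T^{-1}|\mathcal T\cap[0,T]|\to1$ as $T\to\infty$.

\begin{theo}[Soliton resolution in the whole plane]\label{main}
Let $u$ be the solution of \eqref{ZK} with data $u_0\in H^1(\R^2)$. There is a set $\mathcal T$ of density one such that every sequence $t_n\in\mathcal T$, $t_n\to\infty$, has a subsequence with the following property. There exist $J\in\{0,1,\dots,\infty\}$, speeds $c_j>0$, centers $\bz_{j,n}\in\R^2$ and integers $J_n\le J$, $J_n\to J$, such that $|\bz_{j,n}-\bz_{k,n}|\to\infty$ for $j\ne k$ and
\[
u(t_n)=\sum_{j=1}^{J_n}Q_{c_j}(\cdot-\bz_{j,n})+r_n,\qquad \lim_{n\to\infty}\|r_n\|_{L^p(\R^2)}=0\quad\text{for all }2<p<\infty .
\]
Moreover,
\begin{equation}\label{pyth}
M(u_0)=\sum_{j=1}^JM(Q_{c_j})+\lim_n\|r_n\|_{L^2}^2,\qquad
E(u_0)=\sum_{j=1}^JE(Q_{c_j})+\frac12\lim_n\|\nabla r_n\|_{L^2}^2 .
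\end{equation}
\end{theo}

\begin{theo}[Liouville theorem]\label{liou}
Let $u\ne0$ be an $H^1$ solution of \eqref{ZK}. Assume that $\{u(t,\cdot+\bx(t)):t\ge0\}$ is precompact in $H^1(\R^2)$ for some function $\bx:\R_+\to\R^2$. Then $u$ is a solitary wave. In particular, \eqref{ZK} has no breather in $H^1(\R^2)$.
\end{theo}

Nothing is assumed on the size of $u$, on its rate of decay, or on the path $\bx(t)$.

\begin{rema}
If $E(u_0)<0$, then \eqref{pyth} gives $J\ge1$ and $\max_jc_j\ge-4E(u_0)/M(u_0)$. Apply this to the solution of \cite{Val} which behaves at $-\infty$ as two waves of speeds $a\neq b$, with arbitrary centers. After the collision, at most times, it consists of solitary waves and dispersed radiation, and one of the waves has speed at least $(a^2+b^2)/(a+b)$.
\end{rema}

\begin{rema}
We do not prove that $\mathcal T$ can be taken equal to $\R_+$, nor that the speeds are independent of the sequence $t_n$. The proof is specific to dimension $2$.
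\end{rema}

\subsection{Strategy of the proofs}\

\smallskip\noindent\emph{Step 1: invariant measures.} Averaging the translates of a solution in time and space produces a stationary random solution. Such a solution has a mean velocity $\bV=(V_1,V_2)$, at which both its mass and its energy travel. It suffices to show that it is a solitary wave. The treatment of translations is in the spirit of \cite{MV}. See \cite{Cha} for a different use of invariant measures in this context.

\smallskip\noindent\emph{Step 2: a flux inequality.} Tao \cite{Tao1} compared the velocities of mass and energy for defocusing generalized KdV equations. Here the nonlinearity is focusing and the energy flux has no pointwise sign. We prove that its integral is nevertheless always negative, which excludes $V_1=0$. A stronger inequality excludes $V_1<0$, provided that the transverse stress has mean zero. The proof adds an explicit divergence to the integrand, as in \cite{GS}, with a modification needed because $u$ changes sign.

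\smallskip\noindent\emph{Step 3: the transverse stress.} The relevant virial identity involves $\partial_x^{-1}u$ and requires a fixed transverse center. We show that a solution drifting in $y$ would leave a wake of long waves, which contradicts stationarity.

\smallskip\noindent\emph{Step 4: solutions moving to the right.} If $V_1>0$, the monotonicity formulas of \cite{MM01,CMPS} give exponential decay. By analytic continuation along the complex characteristic curves, we show that $u(t+h)-u(t)$, in the moving frame, decays faster than any exponential and then vanishes. This follows the approach of Kuchment and Vainberg \cite{KV} to embedded eigenvalues.

\smallskip
Sections \ref{s2} to \ref{s5} carry out these steps, and the theorems are proved in Section \ref{s6}.

\subsection*{Notations}
We write $\langle a\rangle=(1+|a|^2)^{1/2}$, and $a\lesssim b$ when $a\le Cb$. We set $\tau_{t,\bx}u=u(t+\cdot,\bx+\cdot)$. Decimal numbers are exact unless they are said to be rounded.

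\section{Invariant measures and their velocity}\label{s2}

\subsection{Local conservation laws}
Define $e=\frac12|\nabla u|^2-\frac13u^3$ and
\[
f_M=-3u_x^2-u_y^2+\tfrac43u^3,\qquad
f_E=-\tfrac12\big(3u_{xx}^2+4u_{xy}^2+u_{yy}^2+2u^2(2u_{xx}+u_{yy})+u^4\big).
\]
We also set
\[
F_M(u)=\int f_M,\qquad F_E(u)=\int f_E,\qquad \Theta(u)=\int\big(2u_y^2-\tfrac13u^3\big).
\]
We call $\Theta$ the transverse stress. Integrations by parts give
\begin{align}
\frac d{dt}\int u^2\psi&=\int u^2(\psi_t+\Delta\psi_x)+\int f_M\psi_x-2\int u_xu_y\psi_y,\label{mass}\\
\frac d{dt}\int e\,\psi&=\int f_E\,\psi'+\int\big(\tfrac12|\nabla u|^2+\tfrac13u^3\big)\psi''' .\label{energy}
\end{align}
In \eqref{mass}, $\psi(t,\bx)$ is smooth and bounded with bounded derivatives. In \eqref{energy}, $\psi=\psi(x)$ and $\psi'\in C_c^\infty$. Both identities hold for $H^1$ solutions by approximation. For the second one, recall that the $X^{1,\frac12+}_T$ norm controls $\|\nabla^2u\|_{L^\infty_xL^2_{t,y}}$, by the Kato smoothing estimate \cite{Fam}.

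Fix $K_0>0$. Let $\X$ be the set of solutions with $\sup_t\|u(t)\|_{H^1}\le K_0$, with the topology of $C_{\rm loc}(\R:L^2_{\rm loc})$. A sequence in $\X$ has a subsequence converging in this topology to a distributional solution. The limit lies in $X_T^{1,\frac12+}$ on bounded intervals, so it belongs to $\X$ by uniqueness. Thus $\X$ is a compact metric space on which the $\tau_{t,\bx}$ act continuously.

\subsection{Stationary states}
For $u\in\X\setminus\{0\}$, let $\bz(t)=(z_1(t),z_2(t))$ be the point whose coordinates are the smallest medians of the two marginals of $u^2(t)\,d\bx$. It is a Borel function of $(t,u)$, locally bounded in $t$. On $\Sigma=\{u\in\X\setminus\{0\}:\bz(0)=0\}$ we have the Borel flow $S_tu=\tau_{t,\bz(t)}u$.

A \emph{stationary state} is an ergodic $S_t$-invariant probability measure $\PP$ on $\Sigma$. We denote its expectation by $\EE$. The mass $M>0$ and the energy $E$ are almost surely constant. When no time is indicated, $F_M$, $F_E$ and $\Theta$ are evaluated at $u(0)$.

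\begin{lemm}\label{vel}
Let $\PP$ be a stationary state. There is $\bV\in\R^2$ such that almost surely, for every $\delta>0$,
\begin{equation}\label{ray}
\frac{\bz(t)}t\to\bV\quad\text{and}\quad\int_{|\bx-t\bV|>\delta|t|}u^2(t)\to0\qquad\text{as }t\to\pm\infty .
\end{equation}
Moreover $\EE\|u(0)\|_{H^2}^2<\infty$, $\EE F_M=V_1M$ and $\EE F_E=V_1E$.
\end{lemm}

\begin{proof}
Let $\mathbf F=(F_M,-2\int u_xu_y)$ and $\bV=M^{-1}\EE\mathbf F$. Consider also the tails $\int_{|\bx|>R}(u^2+|\nabla u|^2+|u|^3)(0)$, $R\in\mathbb N$, whose expectations tend to $0$ as $R\to\infty$. Fix $u$ for which Birkhoff's theorem holds, in both time directions, for $\mathbf F$ and for all the tails.

Let $m_T(s)$ be the law of $\bx/T$ under $M^{-1}u^2(sT)\,d\bx$. By \eqref{mass}, these laws are tight and equicontinuous on bounded sets of $s$. Any sequence $T\to\infty$ thus has a subsequence along which they converge locally uniformly in $s$. Because the mean tails are small, the limit is a Dirac mass for almost every $s$, hence for every $s$. Write it $\delta_{\gamma(s)}$. Then $\gamma$ is continuous, $\gamma(0)=0$, and $\bz(sT)/T\to\gamma(s)$ locally uniformly. Passing to the limit in \eqref{mass} with the weight $\psi(\bx/T)$ gives
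\[
\psi(\gamma(s))-\psi(0)=\int_0^s\bV\cdot\nabla\psi(\gamma(s'))\,ds'\qquad\text{for all }\psi\in C_c^\infty(\R^2).
\]
Hence $\gamma(s)=s\bV$, which proves \eqref{ray}.

Next take $\psi(x)$ with $\psi'\in C_c^\infty$, $0\le\psi'\le1$ and $\psi'=1$ near $[-|V_1|,|V_1|]$. Integrate \eqref{energy} on $[0,T]$ with the weight $\psi(x/T)$ and take expectations. By stationarity and \eqref{ray}, the left-hand side tends to $V_1E$. The right-hand side equals
\[
\EE\int f_E(0,\bx)\,\omega_T(x)\,d\bx+o(1),\qquad \omega_T(x)=\frac1T\int_0^T\psi'\Big(\frac{x-z_1(-t)}T\Big)dt .
\]
Here $0\le\omega_T\le1$ and $\omega_T\to1$. Since $f_E\le-\frac14|\nabla^2u|^2+Cu^4$, Fatou's lemma gives the $H^2$ bound. Dominated convergence then gives $\EE F_E=V_1E$.
\end{proof}

\section{The flux inequality}\label{s3}

\begin{propo}\label{flux}
For every $\sigma\ge0$ and every $u\in H^2(\R^2)\setminus\{0\}$,
\[
-2\big(F_E(u)+\sigma E(u)\big)+\frac\sigma3\big(F_M(u)+\sigma M(u)+\Theta(u)\big)>0 .
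\]
\end{propo}

By scaling we may assume $\sigma\in\{0,1\}$. Set
\[
\N(\mu)=3\mu_1^2+\tfrac83\mu_1\mu_2+\mu_2^2,\qquad \mathcal V(u)=u^4+\sigma\big(u^3+\tfrac13u^2\big).
\]
Since $\int u_{xx}u_{yy}=\int u_{xy}^2$, the quantity to be estimated is the integral of
\[
I=\N(u_{xx},u_{yy})+\tfrac43u_{xy}^2-(8u+2\sigma)u_x^2-(4u+\tfrac23\sigma)u_y^2+\mathcal V(u).
\]
We construct a vector field $\Psi$ such that $I+\operatorname{div}\Psi\geq 0$ almost everywhere, with strict inequality where $u\ne0$.

\subsection{Reduction to a polynomial inequality}
Put $U=u+0.45\sigma$, $n=0.16$ and $N=n|\nabla u|^2$. Where $\nabla u\ne0$, let $w$ be the positive solution of $w-N/w^2=U$, and set
\[
X=\frac{u_x^2}{w^2},\qquad Y=\frac{u_y^2}{w^2},\qquad r=n(X+Y)=w-U,\qquad
\chi=\frac2w-\frac U{w^2}-\frac N{2w^4}=\frac{w+r/2}{w^2}.
\]
The first expression for $\chi$ is stationary in $w$. Hence $\partial_U\chi=-w^{-2}$ and $\partial_N\chi=-\frac12w^{-4}$.

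Let $\mu=\mu(u)\in\R^2$ be continuous and piecewise smooth with $\mu(0)=0$; it is chosen below. Let $\phi=(\nabla\N)(\mu)=(6\mu_1+\frac83\mu_2,\ \frac83\mu_1+2\mu_2)$, and define
\[
\Psi=\big(\phi_1u_x-\chi u_x(0.9u_x^2+0.3u_y^2),\ \ \phi_2u_y-\chi u_y(0.75u_x^2+0.21u_y^2)\big),
\]
with $\Psi=0$ where $\nabla u=0$. Differentiation gives, where $\nabla u\ne0$,
\[
\operatorname{div}\Psi=(\phi_1-J_1)u_{xx}+(\phi_2-J_2)u_{yy}-\frac{u_xu_y}{w^2}J_3u_{xy}+w^2(\phi_1'X+\phi_2'Y+D).
\]
Here $J_i=UL_i+nK_i$ for $i=1,2$, and
\begin{align*}
L_1&=2.7X+0.3Y,& K_1&=3.15X^2+4.2XY+0.45Y^2,\\
L_2&=0.75X+0.63Y,& K_2&=1.125X^2+1.32XY+0.735Y^2,\\
J_3&=2.1U+n(1.5X+2.64Y),& D&=0.9X^2+1.05XY+0.21Y^2 .
\end{align*}
Since $w,r\le|U|+N^{1/3}$, the field $\Psi$ is a locally Lipschitz function of $(u,\nabla u)$. It belongs to $W^{1,1}(\R^2)$ for $u\in H^2$, so $\int\operatorname{div}\Psi=0$. Almost everywhere on $\{\nabla u=0\}$ we have $I+\operatorname{div}\Psi=\mathcal V(u)$, which is positive for $u\ne0$.

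On $\{\nabla u\ne0\}$ we minimize $I+\operatorname{div}\Psi$ with respect to the three second derivatives. Write $J=(J_1,J_2)$, $L=(L_1,L_2)$, and
\[
\bar\mu=(0.375,\,0.41),\qquad \N(\bar\mu)=0.999975,\qquad \bar\mu\cdot L=1.32X+0.3708Y .
\]
The result is $I+\operatorname{div}\Psi\ge\Pi_0+\Pi_1$, where
\begin{align*}
\Pi_0&=w^2(D-U\bar\mu\cdot L)+U^2\bar\mu\cdot J-\tfrac14J_2^2-\tfrac1{44}(3J_1-4J_2)^2-\tfrac3{16}XYJ_3^2,\\
\Pi_1&=R+w^2(\alpha_1X+\alpha_2Y)-d\cdot J,
\end{align*}
with $R=\mathcal V-\N(\mu)$, $d=\bar\mu U^2-\mu$, and
\[
\alpha_1=\phi_1'-8u-2\sigma+1.32U,\qquad\alpha_2=\phi_2'-4u-\tfrac23\sigma+0.3708U .
\]

\begin{lemm}\label{pi0}
We have $\Pi_0\ge0.0108\,(X+Y)\,w^2\max(-U,0)$.
\end{lemm}

\begin{proof}
Substituting $w=U+n(X+Y)$ gives $\Pi_0=\pi_2U^2+n\pi_3U+n^2\pi_4$. With coefficients rounded to three decimals,
\begin{align*}
10^3\pi_2&=8.639X^2+159.956XY+7.690Y^2,\\
10^3\pi_3&=19.425X^3+55.238X^2Y+327.328XY^2+12.065Y^3,\\
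10^3\pi_4&=26.719X^4+38.625X^3Y+15.931X^2Y^2+207.136XY^3+17.487Y^4 .
\end{align*}
Denote a binary form by the list of its coefficients. For $X,Y\ge0$ we obtain
\begin{gather*}
10^3\pi_2\ge P_2=[8,159,7],\qquad 0\le10^3\pi_3\le P_3=[20,56,328,13],\\
10^3\pi_4-0.26(X+Y)^4\ge P_4=[26,37,14,206,17].
\end{gather*}
Now
\[
4P_2P_4-P_3^2=[432,\,15480,\,8452,\,-20724,\,22912,\,8052,\,307].
\]
This form is nonnegative because $20724^2<4\cdot8452\cdot22912$. Therefore $\Pi_0\ge0.00026\,n^2(X+Y)^4$. If $U<0$, then $w+|U|=r$, so $w^2|U|\le\frac4{27}r^3$. It remains to note that $0.0108\cdot\frac4{27}n=0.000256$.
\end{proof}

\subsection{The case $\sigma=0$}
Take $\mu=\bar\mu u^2$. Then $d=0$, $\alpha=(\frac1{150},0.0108)U$ and $R=0.000025\,u^4$. Lemma \ref{pi0} gives $\Pi_0+\Pi_1\ge R$.

\subsection{The case $\sigma=1$}
We define $\mu$ on three intervals. The definitions agree at the endpoints.

\smallskip\noindent\emph{The range $u\ge0$.} Set $s=u/(u+\frac8{15})\in[0,1)$ and $h=\frac9{32}+\frac{103}{800}s$, and take
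\[
\mu=\big(\tfrac13u+\tfrac38u^2,\ hu^2\big).
\]
Then $d_1,d_2\ge0$. Using $u(1-s)=\frac8{15}s$, one finds
\begin{align*}
R&=u^4\big(\tfrac{37}{64}-h-h^2-\tfrac{103}{480}(1-s)\big),\\
U\alpha_1-2.7d_1-0.75d_2&=u^2\big(0.0925-0.0321875s-\tfrac{103}{1920}s^2\big),\\
U\alpha_2-0.3d_1-0.63d_2&\ge0.1+(0.029s+0.021s^2-0.072)u+0.0108u^2 .
\end{align*}
The bracket in the first line is concave in $s$ and positive at $s=0$ and $s=1$. The second line is nonnegative. The third is positive for $u\le1$. For $u\ge1$ we have $s\ge0.65$, so it is at least $0.1-0.045u+0.0108u^2>0$.

Thus $U(\alpha_1X+\alpha_2Y)\ge d\cdot L$. Since $nK_i\le\frac32rL_i$, we deduce
\[
w^2(\alpha_1X+\alpha_2Y)\ge(U+2r)\,d\cdot L\ge d\cdot J .
\]
Hence $\Pi_1\ge R$, which is positive for $u>0$.

\smallskip
In the other two ranges we use the bounds
\begin{equation}\label{Kmaj}
nK_1\le r(3.15X+1.05Y),\qquad nK_2\le r(1.125X+0.735Y).
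\end{equation}

\noindent\emph{The range $-0.45\le u<0$.} Set $v=-u$ and take $\mu=(-\frac13v+\frac12v^2-\frac1{10}v^3,\ 0)$. Then $-0.06\le\mu_1\le0$, $d_1,d_2\ge0$, and
\[
nR=0.16\,v^4(0.05+0.3v-0.03v^2)\ge v^4(0.008+0.045v).
\]
By \eqref{Kmaj}, $\Pi_1\ge R+XB_1+YB_2$, where
\begin{align*}
B_1&=Uv^2(0.16-2.07v)+\varkappa r+\alpha_1r^2,& \alpha_1&=0.594+0.68v+1.8v^2,\\
B_2&=(\tfrac29+\tfrac43v)w^2-0.063w,& \varkappa&=0.20199375-0.14775v+0.1925v^2-3.915v^3 .
\end{align*}
As $r=n(X+Y)$, it suffices to prove $nR+rB_i>0$ for $i=1,2$.

If $v\le0.35$, then $(\frac29+\frac43v)U\ge0.063$, so $B_2\ge0$. If $v\ge0.35$, then $rB_2\ge\min_{w\geq 0}(0.68w^3-0.063w^2)>-10^{-4}$, while $nR>3\cdot10^{-4}$.

For $B_1$ we use $r^3\ge2r_*r^2-r_*^2r$ with $r_*=1.25v^3$. It gives
\begin{gather*}
nR+rB_1\ge v^4(0.008+0.045v)-v^2Br+Ar^2,\\
A=\varkappa+2.5\alpha_1v^3,\qquad B=U(2.07v-0.16)+1.5625\alpha_1v^4 .
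\end{gather*}
The Bernstein coefficients of the quintic $A$ on $[0,0.45]$ exceed $0.201$, $0.188$, $0.179$, $0.151$, $0.097$, $0.105$, in this order. So $A\ge0.095$. The polynomial
\[
f=0.055+0.1v-B=0.127-0.9915v+2.07v^2-0.928125v^4-1.0625v^5-2.8125v^6
\]
satisfies $f'''\le0$. On $[0,0.45]$ it therefore lies above the parabola which is tangent to it at $0.27$ and meets it at $0.45$. This parabola is positive, because $f(0.27)>0.0026$, $0<f'(0.27)<0.001$ and $f(0.45)>0.018$. Hence $B\le0.055+0.1v$. We conclude from
\[
(0.055+0.1v)^2<4\cdot0.095\,(0.008+0.045v)\qquad\text{on }[0,0.45].
\]

\noindent\emph{The range $u\le-0.45$.} Set $z=-U\ge0$ and take $\mu=\bar\mu U^2-(0.0578625,\,0)$. Then $d=(0.0578625,\,0)$ and
\[
\alpha=(1.6,\tfrac{17}{15})+(\tfrac1{150},0.0108)U,\qquad R\ge0.007+0.057z+0.39z^2 .
\]
By \eqref{Kmaj}, $J_1\le(X+Y)(3.15w+0.75z)$. With Lemma \ref{pi0},
\[
n(\Pi_0+\Pi_1)\ge nR+(w+z)(1.13w^2-0.183w-0.044z).
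\]
For $w\geq0$ we have $1.13w^3-0.183w^2\ge-0.00072$ and $1.13w^2-0.227w\ge-0.01141$. The right-hand side is thus at least $0.0004-0.0023z+0.018z^2>0$. This completes the proof of Proposition \ref{flux}.\qed

\section{The transverse virial identity}\label{s4}

In this section $\PP$ is a stationary state with velocity $\bV$.

\begin{propo}\label{virial}
If $\bV\ne0$, then $V_2=0$ and $\EE\Theta=0$.
\end{propo}

\subsection{Testing against long waves}
Let $\bn$ be a unit vector with $V:=\bn\cdot\bV\ne0$. By \eqref{ray}, for $R_0$ large the event
\[
G=\big\{|\bn\cdot\bz(t)-Vt|\le\tfrac14|Vt|+R_0\ \text{ for all }t\big\}
\]
has positive probability. For $R\ge\rho\ge R_0$, put $t'=t/(R\rho^2)$ and $x'=\bn\cdot\bx/R$. An \emph{$(R,\rho)$-wave} is a complex solution of $\partial_t\varrho+\partial_x\Delta\varrho=0$ with Schwartz data such that, for a fixed constant $C_0$,
\begin{equation}\label{wave}
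|\varrho|\le\frac{C_0}R\Big(\frac{\mathbf 1_{|x'|\le C_0|t'|}}{\langle t'\rangle^{3/4}\langle x'\rangle^{1/4}}+\frac1{\langle x'\rangle^3}\Big),\qquad
|\nabla\varrho|+R\rho|\partial_t\varrho|\le\frac{C_0}{R\rho}.
\end{equation}
Define
\[
\mathcal W(\varrho)=\EE\Big[\mathbf 1_G\iint u^2\varrho\,d\bx\,dt\Big].
\]

\begin{lemm}\label{wake}
For $\rho$ large, $\mathcal W(\varrho)$ converges absolutely for every $(R,\rho)$-wave. As $\rho\to\infty$, uniformly in $R\ge\rho$,
\[
\mathcal W(\varrho)=M\,\EE\Big[\mathbf 1_G\int_\R\varrho(0,\bz(t))\,dt\Big]+o(1).
\]
If a linear combination $\varrho$ of such waves satisfies $\varrho(0)=\partial_x\varphi_0$ with $\varphi_0$ Schwartz, then $\mathcal W(\varrho)=0$.
\end{lemm}

\begin{proof}
Fix $A$ large. For $|t|\le AR$,
\[
|\varrho(t,\bx)-\varrho(0,\bz(t))|\lesssim R^{-1}\min\big(1,\,A\rho^{-2}+|\bx-\bz(t)|/\rho\big).
\]
By stationarity, these times contribute $o(1)$ to the difference of the two sides. On $G$ we also have $\int_{|t|\ge AR}|\varrho(0,\bz(t))|dt\lesssim A^{-2}$.

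It remains to estimate the part $|t|\ge AR$ of $\mathcal W$. Let $H(t,\bn\cdot\bx)$ be the first bound in \eqref{wave}, and let $\xi(t)=-\bn\cdot\bz(-t)$. By stationarity, this part is at most
\[
\EE\int u^2(0,\bx)\Big(\int_{|t|\ge AR}\mathbf 1_G(S_{-t}u)\,H\big(t,\bn\cdot\bx+\xi(t)\big)\,dt\Big)d\bx .
\]
Call $t$ good if $S_{-t}u\in G$. For good $t$ and any $s$,
\[
|\xi(s)-\xi(t)-V(s-t)|\le\tfrac14|V(s-t)|+R_0 .
\]
Hence $|\xi(t)|\sim|t|$ for the good times in the integral. Also, the good times for which $\xi(t)$ lies in a given interval of length $\ell$ have measure $\lesssim\ell+R_0$.

On a dyadic shell $|t|\sim T$, the function $H(t,\cdot)$ is dominated by an even function, nonincreasing on $\R_+$, with integral $O(1)$ and supremum $O(1/R)$. So each shell contributes $O(1)$ to the inner integral. Unless $|\bn\cdot\bx|\sim T$, we have $|\bn\cdot\bx+\xi(t)|\gtrsim T$. For $\rho$ large, only the term $\langle x'\rangle^{-3}$ is then present, and the shell contributes $O(R^2/T^2)$. Altogether the inner integral is $\lesssim A^{-2}+\mathbf 1_{|\bx|\gtrsim AR}$. We let $\rho\to\infty$ and then $A\to\infty$.

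For the last assertion, let $\varphi$ be the linear solution with data $\varphi_0$. Then $\frac d{dt}\int u\varphi=\int u^2\varrho$. As $|t|\to\infty$, $\varphi(t)$ is bounded in $L^2$ and tends to $0$ in $L^\infty$. Since $u(t,\bz(t)+\cdot)$ has the law of $u(0)$, we get $\EE|\int u\varphi|\to0$.
\end{proof}

\subsection{There is no transverse drift}
We use the coordinates $x_\pm=(x\pm\sqrt3y)/2$ of \cite{GH}, in which $\partial_x\Delta=\frac12(\partial_+^3+\partial_-^3)$ and $\partial_x=\frac12(\partial_++\partial_-)$. Let $V_\pm$ be the corresponding components of $\bV$. By \eqref{sym} we may assume $V_+\ne0$, and we take $\bn\cdot\bx=x_+$.

Suppose that $V_2\ne0$, that is, $V_+\ne V_-$. Let $k$ and $\kappa$ solve the Airy equation $\partial_t+\frac12\partial^3=0$. Choose data whose Fourier transforms are nonnegative bumps, centered at $-V_-/V_+$ and $1$ respectively, with small supports. The standard Airy bounds give $|\kappa|\lesssim\langle t\rangle^{-1/2}$ and $|k|\lesssim\langle t\rangle^{-1/4}\langle x_+\rangle^{-1/4}$. Moreover $|k|\lesssim\langle x_+\rangle^{-3}$ for $|x_+|\ge C|t|$.

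Put $\varrho=k(t,x_+)\kappa(t,x_-)$. Then $\rho^{-1}\varrho(t/\rho^3,\bx/\rho)$ is a $(\rho,\rho)$-wave. Its $x$-frequencies stay away from $0$, because $1-V_-/V_+\ne0$. Lemma \ref{wake}, \eqref{ray} and dominated convergence give $\int\varrho(0,s\bV)\,ds=0$. But this integral is a positive multiple of $\int\widehat k(0,-bV_-/V_+)\,\widehat\kappa(0,b)\,db>0$. Hence $V_2=0$.

\subsection{The transverse position returns to a bounded set}
Now $V_1\ne0$, and we take $\bn=(1,0)$. Choose $k$ and $\kappa$ with
\[
\widehat k\in C_c^\infty((-1,1)),\quad\int k=1,\qquad\widehat\kappa\in C_c^\infty((2,3)),\quad\kappa(0)=1 .
\]
Let $\varrho_R$ be the linear solution with data $R^{-1}k(x/R)\kappa(y/\rho)$. In the variables $(t',x',y/\rho)$, its dispersion relation is $\xi\eta^2+(\rho/R)^2\xi^3$. On the frequency support, the Hessian determinant $12(\rho/R)^2\xi^2-4\eta^2$ is at most $-4$. Stationary phase gives $|\varrho_R|\lesssim R^{-1}\langle t'\rangle^{-1}$, and integration by parts in $\xi$ handles the region $|x'|\ge C|t'|$. So $\varrho_R$ is an $(R,\rho)$-wave, uniformly in $R\ge\rho$.

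Since $\varrho_R(0)-\varrho_\rho(0)$ is the $x$-derivative of a Schwartz function, $\mathcal W(\varrho_R)=\mathcal W(\varrho_\rho)$. As $\rho\to\infty$, the latter tends to $M\PP(G)/|V_1|$. Fix $\rho$ large. Then, for all $R\geq\rho$,
\[
\EE\Big[\mathbf 1_G\frac1R\int|k(z_1(t)/R)|\,|\kappa(z_2(t)/\rho)|\,dt\Big]\ge\frac{\PP(G)}{2|V_1|}.
\]
As $k$ and $\kappa$ decay rapidly, there are $\Lambda_0,c_0>0$ such that, for all large $T$,
\begin{equation}\label{tight}
\frac1{2T}\int_{-T}^T\PP(|z_2(t)|\le\Lambda_0)\,dt\ge c_0 .
\end{equation}

\subsection{End of the proof of Proposition \ref{virial}}
Let $a(y)=\Lambda a_0(y/\Lambda)$, where $\Lambda\ge\Lambda_0$, $0\le a_0'\in C_c^\infty$ and $a_0'=1$ on $[-1,1]$. Let $P$ be the Fourier projection on $|\xi|>\epsilon$. Since $\partial_t\partial_x^{-1}Pu=-P(\Delta u+u^2)$, we have
\begin{align*}
\frac d{dt}\int a\,u_y\,\partial_x^{-1}Pu&=-\int(a'Pu+2aPu_y)(\Delta u+u^2)\\
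&=2\int a'u_yPu_y-\frac12\int a'''uPu-\int(a'Pu+2aPu_y)u^2 .
\end{align*}
The functional on the left is bounded in time. Replacing $P$ by the identity on the right costs $C_\Lambda\|(1-P)u(t)\|_{H^1}$. The expectation of this error is independent of $t$ and tends to $0$ with $\epsilon$. Averaging over $[-T,T]$, we obtain
\[
\lim_{T\to\infty}\frac1{2T}\,\EE\int_{-T}^T\!\int\Big(a'\big(2u_y^2-\tfrac13u^3\big)-\tfrac12a'''u^2\Big)=0 .
\]
By stationarity, the inner integral is $a'(z_2(t))\Theta(u(t))$, up to an error whose $L^1(\PP)$ norm tends to $0$ as $\Lambda\to\infty$, uniformly in $t$. For fixed $S$ and $0\le s\le S$, we may likewise replace $a'(z_2(t))$ by $a'(z_2(t-s))$. After shifting the time, this replaces $\Theta(u(t))$ by its average over $[t,t+S]$. For $S$ large, this average is close to $\EE\Theta$ in $L^1(\PP)$, by the mean ergodic theorem. Letting $T$, $\Lambda$ and $S$ tend to infinity in this order, we deduce from \eqref{tight} that $c_0|\EE\Theta|=0$.\qed

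\section{Rigidity of the solutions moving to the right}\label{s5}

\begin{propo}\label{right}
Let $u\in\X\setminus\{0\}$ and $c>0$. Assume that for every $\delta>0$,
\[
\int_{|\bx-(ct,0)|>\delta|t|}u^2(t)\to0\qquad\text{as }t\to\pm\infty .
\]
Then $u$ is a solitary wave.
\end{propo}

We scale so that $c=1$. The hypothesis is invariant under \eqref{sym}. A function of $t$ is called \emph{subexponential} if it is $O(e^{\delta|t|})$ for every $\delta>0$.

\subsection{Exponential localization}
Let $\psi(s)=\arctan e^{s/4}$ and $\theta=\pm1$. For $t\le t_0$, apply \eqref{mass} with the weight $\psi\big(x+\theta y-t_0-\frac12(t-t_0)-R\big)$. It gives
\[
\frac d{dt}\int u^2\psi\le-\int\big(\tfrac38u^2+\tfrac12|\nabla u|^2\big)\psi'+\frac43\int|u|^3\psi' .
\]
Given a small $\delta$, choose $R_\delta$ such that for all $t$ the mass outside the ball $|\bx-(t,0)|\le R_\delta+\delta|t|$ is less than a small absolute constant. Outside this ball, the cubic term is absorbed, since it is bounded by $\frac43\|u\|_{L^2(\text{outside})}\|u\sqrt{\psi'}\|_{L^4}^2$. Inside the ball, $\psi'\le C_\delta e^{\delta|t_0|-R/4-(t_0-t)/16}$. Finally, $\int u^2\psi\to0$ as $t\to-\infty$. Hence
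\[
\int_{x-t_0+\theta y>R}u^2(t_0)\le C_\delta e^{\delta|t_0|}e^{-R/4}.
\]
The opposite half-planes are treated by \eqref{sym}.

From now on we replace $u$ by $u(t,x+t,y)$. We fix $t_*\in\R$ and set $v=u(t+t_*)-u(t)$. The two pairs $(w,f)=(u,u^2)$ and $(w,f)=\big(v,(u(t+t_*)+u)v\big)$ solve
\[
\partial_tw+\partial_x(\Delta w-w+f)=0 .
\]
Let $\Omega_w$ be the interior of the set of $a\in\R^2$ such that $\|e^{a\cdot\bx}w(t)\|_{L^2}$ is subexponential. It is convex, and we have just shown that $0\in\Omega_u\subset\Omega_v$. Put $\Omega_w'=\Omega_w+\Omega_u$. Since $u$ is bounded in $L^4$, H\"older's inequality shows that $e^{a\cdot\bx}f$ is subexponential in $L^1\cap L^q$ for some $q>1$, locally uniformly in $a\in\Omega_w'$.

\subsection{Analytic continuation}
For $\zeta=a+ib\in\mathbb C^2$, write $\widehat g(t,\zeta)=\int g(t)e^{\zeta\cdot\bx}d\bx$. The tube over $\Omega$ is $T(\Omega)=\Omega+i\R^2$. On $T(\Omega_w)$,
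\begin{equation}\label{ode}
\partial_t\widehat w+p\,\widehat w=\zeta_1\widehat f,\qquad p(\zeta)=\zeta_1(1-\zeta_1^2-\zeta_2^2).
\end{equation}
As the growth in time is subexponential, this implies
\begin{equation}\label{duh}
\widehat w(t,\zeta)=\pm\zeta_1\int_0^\infty e^{\mp ps}\widehat f(t\mp s,\zeta)\,ds\qquad\text{if }\pm\re p>0 .
\end{equation}
We use \eqref{duh} to extend $\widehat w$ holomorphically to $T(\Omega_w')\setminus\{\re p=0\}$, where \eqref{ode} still holds. Let $\Z_w$ be the set of points of $T(\Omega_w')\cap\{\re p=0\}$ near which $\widehat w(0,\cdot)$ has no holomorphic extension. It does not meet $T(\Omega_w)$. By \eqref{ode}, any other time gives the same set.

In the coordinates $\zeta_\pm=\zeta_1\pm\zeta_2/\sqrt3=a_\pm+ib_\pm$, we have
\[
2p=h(\zeta_+)+h(\zeta_-),\qquad h(z)=z-z^3,\qquad\re h(a+ib)=a(1-a^2+3b^2).
\]

\begin{lemm}\label{leaf}
\emph{(i)} Let $\gamma$ be a path in $T(\Omega_w')$ along which $p$ is a constant in $i\R$ and $\nabla p\ne0$. Then $\gamma$ is either contained in $\Z_w$ or disjoint from it.

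\emph{(ii)} Let $\mathcal O\subset\Omega_w'\cap\{a_+>0,\ a_->0\}$ be open and convex. If $\mathcal O$ meets $\Omega_w$ and $T(\mathcal O)\cap\Z_w=\emptyset$, then $\mathcal O\subset\Omega_w$.
\end{lemm}

\begin{proof}
Assertion (i) is a simple case of the propagation of analyticity along complex curves \cite{HT}. Near a point of $\gamma$, take holomorphic coordinates $(\pi,\varsigma)$ in a bidisc, with $\pi=p-p(\gamma)$. It suffices to show that if $\widehat w$ extends near one point $(0,\varsigma_1)$, then it extends near every $(0,\varsigma)$.

For small $\epsilon>0$, expand $\widehat w=\sum_kg_k(\varsigma)(\pi-\epsilon)^k$. For each $\epsilon'<\epsilon$ we have $|g_k|\lesssim(\epsilon')^{-k}$ locally in $\varsigma$. Near $\varsigma_1$ we have $|g_k|\lesssim(2\epsilon)^{-k}$. By the two-constants theorem, the radius of convergence exceeds $\epsilon$ locally uniformly in $\varsigma$. The sum agrees with $\widehat w$ on $\re\pi<0$ for $\varsigma$ near $\varsigma_1$, hence everywhere by the identity theorem.

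For (ii), let $a$ stay in a compact subset of $\mathcal O$. Then $\re p\gtrsim|b|^2$ for $|b|\ge B$, if $B$ is large. On this set of $b$, the function $|\zeta_1|e^{-s\re p}$ has $L^r$ norm $\lesssim s^{-1/2-1/r}e^{-s}$. This is integrable in $s$ when $\frac1r=\frac1q-\frac12<\frac12$. By \eqref{duh} and the Hausdorff-Young inequality, $\|\widehat w(t,a+ib)\|_{L^2(|b|\ge B)}$ is subexponential.

For $|b|\le B$ and $\delta>0$, use \eqref{duh} where $|\re p|\ge2\delta$, and integrate \eqref{ode} from $t=0$ elsewhere. This gives $|\widehat w|\le C_\delta e^{3\delta|t|}$. The Paley-Wiener theorem concludes the proof.
\end{proof}

On the square $0<a_\pm<1$ we have $\re p>0$. If $a$ is in this square and $a/2\in\Omega_u$, then $a\in\Omega_u$, by Lemma \ref{leaf}(ii) applied near the segment $[a/2,a]$. So $\Omega_u$ contains the square. By symmetry and convexity, it contains the hexagon
\[
\mathcal H=\{|a_+|<1,\ |a_-|<1,\ |a_+-a_-|<1\},
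\]
which contains the disc $|a|<\sqrt3/2$. In particular $2\mathcal H\subset\Omega_u'\subset\Omega_v'$.

\subsection{A uniform bound in the transverse direction}
Set $\G_\mu(t)=\int u^2(t)e^{\mu y}$. By complex interpolation with the $H^1$ bound,
\begin{equation}\label{interp}
\|e^{\vartheta\mu y/2}u(t)\|_{H^{1-\vartheta}}\lesssim\G_\mu(t)^{\vartheta/2},\qquad0\le\vartheta\le1 .
\end{equation}

\begin{lemm}\label{lin}
Let $\mu\ge2\rho>0$ and $\theta\in\{0,\frac14\}$. Assume that $(0,\mu')\in\Omega_w$ and $|\widehat f(t,i\xi,\mu'+i\eta)|\le B\langle t\rangle^\theta$ for all $|\mu'-\mu|\le\rho$ and all $t,\xi,\eta$. Then
\[
|\widehat w(0,i\xi,\mu+i\eta)|\le C_\rho B\,\mu^{-1}\langle\eta\rangle^{-1}(1+|\xi|^{-\theta}).
\]
\end{lemm}

\begin{proof}
At $(i\xi,\mu'+i\eta)$ we have $\re p=2\mu'\xi\eta$. So \eqref{duh} gives $|\widehat w|\lesssim B(\mu|\eta|)^{-1}(1+|\xi\eta|^{-\theta})$. This suffices for $|\eta|\ge\rho/2$. For the other values of $\eta$, apply the maximum principle in the disc $|\zeta_2-\mu|\le\rho$ to $((\zeta_2-\mu)^2-\rho^2)^2\widehat w$. On the boundary of the disc, the first factor has modulus $4\rho^2\eta^2$.
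\end{proof}

\begin{lemm}\label{ybound}
For $|\mu|<2/\sqrt3$, the function $\G_\mu$ is bounded on $\R$.
\end{lemm}

\begin{proof}
\emph{Step 1: polynomial growth.} Apply \eqref{duh} at $t=0$ and $\zeta=(1/T,1/2)$, where $0<p<1/T$. Since $u^2\ge0$ and $\widehat u(0,\zeta)$ stays bounded, we get $\int_{-T}^0\int_{x>-T}u^2e^{y/2}\lesssim T$. The region $x<-T$ is negligible, because $(-\frac14,\frac12)\in\Omega_u'$. With \eqref{sym}, this gives $\int_{-T}^T\G_{1/2}\lesssim T$ for $T\ge1$.

Let $m(t,Y)$ be the mass in $\{y>Y\}$, defined with a smooth cutoff. By \eqref{mass} it is uniformly Lipschitz in $t$. Hence $m(t,Y)^2\lesssim\int_{t-1}^{t+1}m(s,Y)ds\lesssim\langle t\rangle e^{-Y/2}$. It follows that $\G_{1/5}\lesssim\langle t\rangle^{1/2}$. By H\"older's inequality, $\G_\lambda\lesssim\langle t\rangle^{1/8}$ for $\lambda=1/20$.

\smallskip\emph{Step 2: renormalization.} Suppose that $\G_\lambda$ is unbounded. Let $t_n$ maximize $\G_\lambda(t)(n+|t|)^{-1/4}$, and write $\G_\lambda(t_n)=e^{\lambda y_n}$. Then $y_n\to\infty$. The solutions $u_n=u(t_n+\cdot,\cdot,y_n+\cdot)$ satisfy
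\begin{equation}\label{norm}
\int u_n^2(0)e^{\lambda y}=1,\qquad\int u_n^2(s)e^{\lambda y}\le(1+|s|)^{1/4}.
\end{equation}
By \eqref{ode}, $\int ue^{\mu y}$ is conserved. So $\int u_ne^{\mu y}\to0$, uniformly for $\mu\in[\lambda/8,\lambda/4]$.

\smallskip\emph{Step 3: local vanishing.} Let $\kappa\ge0$ be a bump supported in $(\lambda/8,\lambda/4)$. Let $\psi$ increase from $0$ to $1$, with $\psi'\in C_c^\infty$ and $\psi'(0)>0$. For $L\ge1$ and $x_0\in\R$, set
\[
\varphi(s,\bx)=\int\kappa(\mu)e^{\mu y}\,\psi\Big(\frac{x-x_0+(1-\mu^2)s}L\Big)d\mu .
\]
Then $\varphi_s+\varphi_{xyy}-\varphi_x=0$, so
\[
\frac d{ds}\int u_n\varphi=\int u_n^2\varphi_x+\int u_n\varphi_{xxx}.
\]
By the exponential localization, $\int u_n\varphi$ tends to $0$ as $s\to-\infty$. As $s\to+\infty$, it tends to $\int\kappa(\mu)\int u_ne^{\mu y}\,d\mu$, which is $o(1)$ as $n\to\infty$.

Take the Fourier transform of $\varphi_x$ in $x$ and integrate by parts three times in $\mu$. The result is bounded by $C\omega(y)\langle L\xi\rangle^{-3}\langle s\xi\rangle^{-3}$, with $\omega=\langle y\rangle^3(e^{\lambda y/8}+e^{\lambda y/4})$. Therefore $\|\varphi_{xxx}\|_{L^2_x}\lesssim\omega(y)(L+|s|)^{-5/2}$. Together with \eqref{norm}, this yields
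\[
\iint u_n^2\varphi_x\le o(1)+CL^{-11/8},
\]
uniformly in $x_0$. Now $\varphi_x\ge0$. For each $A$, and $L$ large, $\varphi_x\ge c_A/L$ on $\{|s|+|x-x_0|+|y|\le A\}$. Letting $n\to\infty$ and then $L\to\infty$, we find that the integral of $u_n^2$ over this set tends to $0$, uniformly in $x_0$.

Local masses are Lipschitz in time. The Gagliardo-Nirenberg inequality on unit squares then gives $\|u_n(s)\|_{L^4(|y|\le A)}\to0$ for all $s$ and $A$.

\smallskip\emph{Step 4: contradiction.} Let $\mu=7\lambda/8$. By Step 3 and \eqref{norm}, $u_n^2(s)e^{\mu y}\to0$ in $L^1+L^2$ for each $s$. By \eqref{duh} and dominated convergence, $\widehat{u_n}(0,i\xi,\mu+i\eta)\to0$ in $L^2_{\rm loc}(\{\xi\eta\ne0\})$. By Lemma \ref{lin}, these functions are dominated by $C\langle\eta\rangle^{-1}(1+|\xi|^{-1/4})$. Hence $e^{\mu y}u_n(0)\to0$ in $H^{-3/4}$. By \eqref{interp}, $e^{\lambda y/8}u_n(0)$ is bounded in $H^{3/4}$. Pairing the two contradicts \eqref{norm}. So $\G_\lambda$ is bounded.

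\smallskip\emph{Step 5: larger exponents.} Suppose that $\G_\mu$ is bounded, and let $0<\mu'<\min(\mu,\sqrt3/2)$ and $0<\nu<\mu/4$. Lemma \ref{lin}, applied to all time translates of $u$, bounds $e^{\mu'y}u$ in $H^{-s}$ for every $s>\frac12$. By \eqref{interp}, $e^{\nu y}u$ is bounded in $H^s$ for some $s>\frac12$. So $\G_{\mu'+\nu}$ is bounded. By iteration we reach every $\mu$ below the solution $2/\sqrt3$ of $\mu=\sqrt3/2+\mu/4$. Negative exponents follow from \eqref{sym}.
\end{proof}

\subsection{Faster than exponential decay of $v$}

\begin{lemm}\label{entire}
We have $\Omega_v=\R^2$.
\end{lemm}

\begin{proof}
The function $h$ maps $i\R$ homeomorphically onto itself. For $\tau\in\R$, let $P_\tau$ be the point with $\zeta_+=1$, $\zeta_-\in i\R$ and $p=i\tau$.

\smallskip\emph{Step 1: $P_\tau\notin\Z_u\cup\Z_v$ for $\tau\ne0$.} Let $\zeta_+$ decrease from $1$ to $0$ along the real axis, and continue the root $\zeta_-$ of $h(\zeta_-)=2i\tau-h(\zeta_+)$. If $|a_-|=1/\sqrt3$, then $|\re h(\zeta_-)|\ge\max_{[0,1]}h$. Equality holds only for $b_-=0$, which would force $\tau=0$. Hence $|a_-|<1/\sqrt3$ and $h'(\zeta_-)\ne0$ along the whole path. The path stays in $T(2\mathcal H)$ and ends at a point with $a=0$. Lemma \ref{leaf}(i) applies.

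\smallskip\emph{Step 2: $P_0\notin\Z_v$.} Let $\gamma$ be a path $(\cos\theta,\sin\theta)$, with $\theta$ going from $\pi/3$ to $\pi/2+i\epsilon$ and avoiding $\pi/2$. We take $\epsilon$ and $|\operatorname{Im}\theta|$ small. Then $\gamma$ lies in $T(2\mathcal H)$, and $p=0$, $\nabla p\ne0$ along it. It joins $P_0$ to $\zeta^*=(-i\sinh\epsilon,\cosh\epsilon)$.

A point near $\zeta^*$ with $p=i\tau$ is joined to $P_\tau$, inside its level set, by a path close to $\gamma$. By Step 1, $\Z_u$ is therefore contained in $\{p=0\}$ near $\zeta^*$. In the local coordinates $(\zeta_1,p)$, we get a Laurent expansion
\[
\widehat u(t,\zeta)=\sum_{k\in\mathbb Z}g_k(t,\zeta_1)p^k .
\]
Let $\zeta_1$ be imaginary. Since $\cosh\epsilon<2/\sqrt3$, Lemma \ref{ybound} and \eqref{duh} give $|\widehat u|\lesssim1/|\re p|$. On the circle $|p|=r$ we have $|p^2+r^2|=2r|\re p|$. Integrating $(p^2+r^2)p^k\widehat u$ over this circle gives
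\[
g_{-k-3}+r^2g_{-k-1}=O(r^{k+2})\qquad(k\ge0,\ r\to0).
\]
Hence $g_k=0$ for $k\le-2$. By \eqref{ode}, $\partial_tg_{-1}=-g_{-2}=0$.

Thus the principal part of $\widehat v(0)=\widehat u(t_*)-\widehat u(0)$ vanishes for imaginary $\zeta_1$, and so for all $\zeta_1$. This means that $\zeta^*\notin\Z_v$. Lemma \ref{leaf}(i) along $\gamma$ gives $P_0\notin\Z_v$.

\smallskip\emph{Step 3: induction along a ray.} We use the coordinates $(a_+,a_-)$. Suppose that $(r,0)\in\overline{\Omega_v}$ for some $r\ge1$; this is true for $r=1$. Then the rectangle $\mathcal R=[0,r+\frac14]\times[0,\frac14]$ lies in $\Omega_v+\mathcal H\subset\Omega_v'$.

Take $\zeta\in T(\mathcal R)$ with $a_+>0$ and $\re p=0$. Then $\re h(\zeta_+)=-\re h(\zeta_-)\le0$, so $a_+^2\ge1+3b_+^2$. It follows that $\re h'(\zeta_+)<0<\re h'(\zeta_-)$. Follow the flow
\[
\dot\zeta_+=1/h'(\zeta_+),\qquad\dot\zeta_-=-1/h'(\zeta_-).
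\]
It preserves $p$, decreases $a_+$ and $a_-$, and decreases $\re h(\zeta_-)$ at unit speed. In finite time it reaches a point with $a_-=0$ and $a_+=(1+3b_+^2)^{1/2}$. From there, slide $\zeta_+$ to $1$ along this hyperbola, adjusting $\zeta_-\in i\R$ to keep $p$ constant.

This path stays in $T(\mathcal R)$, has $\nabla p\ne0$, and ends at some $P_\tau$. So $\zeta\notin\Z_v$. By Lemma \ref{leaf}(ii), the interior of $\mathcal R$ lies in $\Omega_v$. In particular $(r+\frac14,0)\in\overline{\Omega_v}$.

Hence $\overline{\Omega_v}$ contains the positive $a_+$-axis. By \eqref{sym} it contains the other three half-axes, and the lemma follows by convexity.
\end{proof}

\subsection{End of the proof of Proposition \ref{right}}
For the pair $(v,f)$, define
\[
\mathcal A(\mu)=\sup_{t,\xi,\eta}\langle\eta\rangle|\widehat v(t,i\xi,\mu+i\eta)|,\qquad
\mathcal B(\mu)=\sup_{t,\xi,\eta}|\widehat f(t,i\xi,\mu+i\eta)| .
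\]
By Lemmas \ref{lin} and \ref{entire}, for $\mu\ge\frac18$,
\[
\mathcal A(\mu)\le\frac C\mu\sup_{|\mu'-\mu|\le1/16}\mathcal B(\mu').
\]
By Lemma \ref{ybound} and \eqref{interp}, $e^{\nu y}u$ is bounded in $H^{3/4}$ for $|\nu|\le\frac18$. Write $\widehat f$ as a convolution and use the Cauchy-Schwarz inequality, noting that $\langle\xi\rangle^{-3/4}\langle\eta\rangle^{-1}\in L^2(\R^2)$. This gives
\[
\mathcal B(\mu')\le C\mathcal A(\mu)\qquad\text{for }|\mu'-\mu|\le\tfrac18 .
\]
The constants do not depend on $\mu$. Since $\mathcal B$ is bounded on $[0,1]$, the two inequalities show inductively that $\mathcal A(\mu)<\infty$ for all $\mu\ge\frac18$. They also give $\mathcal A(\mu)\le C^2\mu^{-1}\mathcal A(\mu)$. Taking $\mu$ large, we conclude that $v=0$.

As $t_*$ is arbitrary, $u$ is independent of time in the moving frame. Then $u=(1-\Delta)^{-1}u^2>0$, so $u$ is a translate of $Q$.\qed

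\section{Proof of the main results}\label{s6}

\subsection{Classification of the stationary states}

\begin{propo}\label{class}
Every stationary state is carried by solitary waves.
\end{propo}

\begin{proof}
Suppose that $V_1\le0$, and set $\sigma=-V_1$. By Lemma \ref{vel}, almost surely $u(0)\in H^2\setminus\{0\}$, and
\[
\EE F_E+\sigma E=0,\qquad\EE F_M+\sigma M=0 .
\]
Taking expectations in Proposition \ref{flux} gives $\sigma\,\EE\Theta>0$. This is absurd if $\sigma=0$, and it contradicts Proposition \ref{virial} if $\sigma>0$.

Hence $V_1>0$, and $V_2=0$ by Proposition \ref{virial}. By \eqref{ray}, Proposition \ref{right} applies almost surely.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose $K_0$ such that $u\in\X$. Let $\mathcal S$ be the closed subset of $\X$ formed by $0$ and the solitary waves. On the locally compact space $\X\setminus\{0\}$, consider the measures
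\[
\nu_T=\frac1T\int_0^T\int_{\R^2}\delta_{\tau_{t,\bx}u}\,d\bx\,dt .
\]
They satisfy $\int\|v(0)\|_{L^2([0,1]^2)}^2\,\nu_T(dv)=M(u)$. In particular they are uniformly bounded on compact sets. Any vague limit $\nu$, as $T\to\infty$, is invariant under all the $\tau_{t,\bx}$.

The map $(v,\bx)\mapsto\tau_{0,\bx}v$ identifies $\Sigma\times\R^2$ with $\X\setminus\{0\}$. Invariance in space gives $\nu=\PP_0\otimes d\bx$, with $\int M\,d\PP_0\le M(u)$. Time translations act as skew products over $S_t$, so $\PP_0$ is $S_t$-invariant. It is finite on each invariant set $\{M>\epsilon\}$. By ergodic decomposition and Proposition \ref{class}, $\nu$ is carried by $\mathcal S$. Consequently,
\[
\frac1T\int_0^T\int_{\R^2}\Phi(\tau_{t,\bx}u)\,d\bx\,dt\to0\qquad\text{for all }\Phi\in C_c(\X\setminus\mathcal S).
\]

Take countably many such functions $\Phi_k\ge0$ whose positivity sets cover $\X\setminus\mathcal S$. There is a set $\mathcal T$ of density one such that, for each $k$, $\int\Phi_k(\tau_{t,\bx}u)\,d\bx\to0$ as $t\to\infty$ in $\mathcal T$. Let $t_n\in\mathcal T$ tend to infinity, and suppose that $\tau_{t_n,\bx_n}u\to v$ in $\X$. If $\Phi_k(v)>0$, then $\Phi_k(\tau_{t_n,\bx_n+\bx}u)$ is bounded below for small $\bx$ and large $n$, which is impossible. So $v\in\mathcal S$. We have proved:
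\begin{equation}\label{weak}
\text{every nonzero weak limit of translates of $u(t_n)$ is a translate of some }Q_c .
\end{equation}

We now use the profile decomposition of bounded sequences in $H^1(\R^2)$ \cite{HK}. Along a subsequence, there are centers $\bz_{j,n}$ diverging from each other, and weak limits $W_j$ of $u(t_n,\cdot+\bz_{j,n})$, such that the remainders $r_n^l=u(t_n)-\sum_{j\le l}W_j(\cdot-\bz_{j,n})$ satisfy
\[
\lim_{l\to\infty}\limsup_{n\to\infty}\|r_n^l\|_{L^p}=0\qquad(2<p<\infty).
\]
Moreover, the squared $L^2$ norms of the function and of its gradient decouple asymptotically. By \eqref{weak}, after shifting the centers, the nonzero $W_j$ are of the form $Q_{c_j}$. The integral of $u^3$ also decouples, since the centers diverge and the remainders are small in $L^3$. If there are infinitely many nonzero profiles, we let $l=J_n$ tend to infinity slowly enough. This proves Theorem \ref{main}.\qed

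\subsection{Proof of Theorem \ref{liou}}
Take $t_n\to\infty$ in $\mathcal T$. Along a subsequence, $u(t_n,\cdot+\bx(t_n))$ converges strongly in $H^1$. The limit has mass $M(u)>0$, so by \eqref{weak} it is a translate of some $Q_c$. Hence $M(u(0))=M(Q_c)$ and $E(u(0))=E(Q_c)$. By the variational characterization of the ground state, $u(0)$ is a translate of $Q_c$.\qed

\end{document}
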